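\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\def\IC{{\mathbb C}}
\def\ID{{\mathbb D}}
\def\IE{{\mathbb E}}
\def\IP{{\mathbb P}}
\def\IQ{{\mathbb Q}}
\def\IR{{\mathbb R}}
\def\IZ{{\mathbb Z}}
\def\bG{{\bf G}}
\def\bH{{\bf H}}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\cL{{\cal L}}
\def\cM{{\cal M}}
\def\cN{{\cal N}}
\def\cO{{\cal O}}
\def\cP{{\cal P}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}
\def\cU{{\cal U}}
\def\fp{{\mathfrak p}}
\def\n{\noindent}
\def\ov{\overline}
\def\wt{\widetilde}
\def\ve{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
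\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE \bf On Ulam Stability of Higher Rank Lattices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

S.~Ulam \cite{Ul} asked when a map that almost respects a group law has to lie near a homomorphism. We study this problem for maps $\mu:\Gamma\to U(n)$ with $\mu(e)=Id$, distances being measured in the operator norm. Following Burger, Ozawa and Thom \cite{BOT}, put
\[
\df(\mu)=\sup_{\gamma,\eta\in\Gamma}\|\mu(\gamma\eta)-\mu(\gamma)\mu(\eta)\|,\qquad
D(\mu)=\inf_{\nu\in\Hom(\Gamma,U(n))}\|\mu-\nu\|,
\]
where $\|\mu-\nu\|=\sup_\gamma\|\mu(\gamma)-\nu(\gamma)\|$. One calls $\mu$ a $\delta$-representation if $\df(\mu)\le\delta$. Let $F^{fd}_\Gamma(\delta)$ be the supremum of $D(\mu)$ over all $\delta$-representations in all finite dimensions. The group $\Gamma$ is Ulam stable if $F^{fd}_\Gamma(\delta)\to0$ as $\delta\to0$.

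\medskip
Amenable groups are stable even when infinite dimensional Hilbert spaces are allowed \cite{Ka}, and according to the recent preprint \cite{OAI} no other countable group is. In finite dimensions the picture is different. Lattices in simple Lie groups of rank one are not Ulam stable \cite{BOT}, but one has:

\begin{theorem}\label{BOT} {\rm (\cite{BOT}, Thm.~1.3)}

\medskip
If $n\ge3$ and $\cO_S$ is a localization of the ring of integers of a number field, then $SL(n,\cO_S)$ is Ulam stable.
\end{theorem}

The same article raises the question of Ulam stability for all irreducible lattices of higher rank, and proves stability in each fixed dimension for lattices in $SL(n,\IR)$, $n\ge3$. Gamm \cite{Ga} extended Theorem \ref{BOT} to $n=2$ when $\cO_S$ has infinitely many units. The most general result we know of is that of Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR}. They prove stability when every simple factor of the ambient group satisfies a condition, Property-$G(\mathcal Q_1,\mathcal Q_2)$, on the bounded cohomology of two parabolic subgroups. It holds for $SL(n,\IR)$ with $n\ge4$, and for complex and non-archimedean simple groups of higher rank. It fails for $SL(3,\IR)$, for all Hermitian groups and for all factors of rank one, and the general case is posed in \cite{GLMR} as an open problem. For simple Lie groups we give the complete answer.

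\begin{theorem}\label{main}
Every lattice $\Gamma$ in a connected simple Lie group with finite centre and real rank at least two is Ulam stable. In fact there is $c=c(\Gamma)$ with
\[
F^{fd}_\Gamma(\delta)\le c\,\delta,\quad\forall\delta\ge0\,.
\]
\end{theorem}

The order of this bound is optimal, see \cite{BOT}, Section 2. Most of the proof works in greater generality. Let $G=G_\infty\times G_1\times\dots\times G_m$. Here $G_\infty$ is a (possibly trivial) connected semisimple Lie group with finite centre and no compact factors, and each $G_i$ is the group of rational points of a simply connected, isotropic, absolutely almost simple group over a non-archimedean local field. We call a lattice $\Gamma<G$ a {\it higher rank lattice} if the ranks of the simple factors of $G$ add up to at least two, and $\Gamma$ is irreducible, in the sense that $\Gamma G'$ is dense for every simple factor $G'$. By a projective representation we mean a map $\nu:\Gamma\to U(n)$ with $\nu(e)=Id$ and $\nu(\gamma)\nu(\eta)=\omega(\gamma,\eta)\nu(\gamma\eta)$ for a scalar function $\omega$, its multiplier.

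\begin{theorem}\label{proj}
Let $\Gamma<G$ be a higher rank lattice. Every finite dimensional $\delta$-representation of $\Gamma$ is $C\delta$-close to an orthogonal direct sum of projective representations, where $C$ depends only on $G$.
\end{theorem}

Whether the multipliers can be removed is an arithmetic matter. Let $\Pi=\pi_1(G_\infty)$; this group is infinite exactly when $G$ has a Hermitian factor. Replacing $G_\infty$ by its universal cover and taking the preimage of $\Gamma$ gives a central extension
\[
1\longrightarrow\Pi\longrightarrow\wt\Gamma\longrightarrow\Gamma\longrightarrow1\,.
\]
We say that $\Gamma$ has {\it property} (D) if $\Pi$ has finite image in the profinite completion of $\wt\Gamma$.

\begin{theorem}\label{crit}
A higher rank lattice $\Gamma<G$ is Ulam stable if and only if it has property {\rm (D)}. More precisely:
\begin{itemize}
\item[{\rm (1)}] If {\rm (D)} holds, then there is $c$ with $F^{fd}_\Gamma(\delta)\le c\,\delta$ for all $\delta\ge 0$. If $G$ has no Hermitian factor, $c$ depends only on $G$.
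\item[{\rm (2)}] If {\rm (D)} fails, then $F^{fd}_\Gamma(\delta)\ge\sqrt2$ for all $\delta>0$.
\end{itemize}
\end{theorem}

Deligne \cite{De} derived (D) from the congruence subgroup property. The latter is still open for many cocompact lattices, for instance in $SU(p,q)$ and in $SL(2,\IR)\times SL(2,\IR)$. We get around it by using rational curves on Shimura varieties in positive characteristic.

\begin{theorem}\label{deligne}
Let $\Gamma$ be a higher rank lattice in a Lie group $G=G_\infty$ which has a compact Cartan subgroup. Then $\Gamma$ has property {\rm (D)}.
\end{theorem}

Hermitian groups have compact Cartan subgroups, so Theorem \ref{main} is contained in the following statement.

\begin{corollary}\label{semi}
Let $\Gamma<G$ be a higher rank lattice. Then $\Gamma$ is Ulam stable, with a linear bound, in each of the following cases:
\begin{itemize}
\item[{\rm (1)}] $G$ has no Hermitian factor;
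\item[{\rm (2)}] $G=G_\infty$ has a compact Cartan subgroup, for instance all factors are Hermitian;
\item[{\rm (3)}] $G=G_\infty$ and $\Gamma$ is not cocompact.
\end{itemize}
\end{corollary}

For products of simple Lie groups this falls short of the full answer in one situation: $\Gamma$ is cocompact, and $G$ has both a Hermitian factor and a factor without compact Cartan subgroup. There we prove Ulam stability only when the congruence kernel is central, which is conjectured to be always the case.

\medskip\n
{\bf Question:} Do cocompact irreducible lattices in $SL(2,\IR)\times SL(2,\IC)$ have property (D)?

\medskip
To prove Theorem \ref{proj} we induce $\mu$ to $G$, correct it to an exact action on each minimal parabolic subgroup containing a fixed split torus (Section 2), and show that these actions fit together modulo a central torus (Section 3). The use of parabolic subgroups and of Mautner's lemma follows Burger--Monod \cite{BM}, Monod--Shalom \cite{MS} and \cite{GLMR}. Assembling an action from its contracted subgroups is in the spirit of Damjanovi\'c--Katok \cite{DK}. Theorem \ref{crit} is proved in Section 4. Its negative part is modelled on Kazhdan's surface group examples \cite{Ka}, and Deligne's theorem plays a similar role in the work \cite{BLSW} on pointwise Frobenius stability. The curves in Section 5 are unitary versions of the pencils of Moret-Bailly \cite{MB}; for Hilbert modular surfaces see \cite{BG}.

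\section{Lifts of subgroups: definitions and lemmas}

Let $\Gamma<G$ be a higher rank lattice and $X=G/\Gamma$, with its invariant probability measure. Choose a Borel section $s:X\to G$ and let
\[
\kappa(g,x)=s(gx)^{-1}g\,s(x)\in\Gamma
\]
be the associated cocycle. We have $\kappa(g,x)=\gamma$ if and only if $s(x)\in g^{-1}s(X)\gamma$. Since translations act continuously on $L^1(G)$, the map $g\mapsto\kappa(g,\cdot)$ is therefore continuous for convergence in measure.

\medskip
Fix $n$ and let $\cA=L^\infty(X,M_n(\IC))$. Besides the essential supremum $\|\cdot\|$ of the operator norm we use on $\cA$ the Hilbert norm $\|T\|_2=(\int_X\tr T^*T)^{1/2}$. Let $\cU$ be the unitary group of $\cA$ with the topology given by $\|\cdot\|_2$. Then $\cG=G\times\cU$, with the product
\[
(g,u)(h,v)=(gh,(u\circ h)\,v),
\]
is a topological group containing $\cU$ as a normal subgroup. We say that $y=(g,u)$ lies above $g$. Conjugation on $\cU$ extends to an action of $\cG$ on $\cA$ by $*$-automorphisms,
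\[
yTy^{-1}=(uTu^*)\circ g^{-1}.
\]
This action preserves both norms, and its orbit maps are continuous for $\|\cdot\|_2$. We write $(g,u)\sim_\ve(g,v)$ if $\|u-v\|\le\ve$. This relation is invariant under left and right multiplication.

\medskip
A $\delta$-representation $\mu:\Gamma\to U(n)$ induces the map
\[
\ov\mu:G\to\cG,\qquad\ov\mu(g)=\big(g,\mu(\kappa(g,\cdot))\big),
\]
which satisfies $\ov\mu(g)\ov\mu(h)\sim_\delta\ov\mu(gh)$.

\begin{definition}
A lift of a closed subgroup $H<G$ is a continuous homomorphism $\rho:H\to\cG$ such that $\rho(h)$ lies above $h$ for all $h\in H$. It is an $\ve$-lift if moreover $\rho(h)\sim_\ve\ov\mu(h)$ for all $h\in H$.
\end{definition}

The first lemma is Kazhdan's theorem for an amenable action. The averaging is the one used in \cite{BOT}, Thm.~3.2, where it is attributed to Shtern.

\begin{lemma}\label{exist}
If $\delta\le\frac1{32}$, every closed amenable subgroup $P<G$ has a $2\delta$-lift.
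\end{lemma}

\begin{proof}
Let $\Gamma$ act on the right on $L^\infty(\Gamma\times G/P,M_n(\IC))$ by $f^\eta(\gamma,b)=f(\gamma\eta^{-1},\eta b)$. The action of $\Gamma$ on $G/P$ is amenable (\cite{Zi}, 4.3.7). Hence, by \cite{AEG}, there is a $\Gamma$-equivariant conditional expectation $\IE$ of this algebra onto its subalgebra $L^\infty(G/P,M_n(\IC))$.

Let $c$ be a map from $\Gamma$ to the unitary group of the subalgebra whose defect $\sup_{\eta,\theta}\|c(\eta\theta)-c(\eta)^\theta c(\theta)\|$ is at most $\ve\le\frac1{32}$. Put $V(\gamma,b)=c(\gamma)(b)$ and $w(\eta)=(V^\eta)^*V$. Then $w(\eta\theta)=w(\eta)^\theta w(\theta)$, and $r(\eta)=w(\eta)-c(\eta)$ has norm at most $\ve$. For $c'=\IE w$ we get
\begin{align*}
c'(\eta\theta)-c'(\eta)^\theta c'(\theta)&=\IE\big(r(\eta)^\theta r(\theta)\big)-\big(\IE r(\eta)\big)^\theta\,\IE r(\theta),\\
1-c'(\eta)^*c'(\eta)&=\IE\big(r(\eta)^*r(\eta)\big)-\big(\IE r(\eta)\big)^*\,\IE r(\eta).
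\end{align*}
Both right hand sides have norm at most $2\ve^2$. So the unitary part $c_1(\eta)$ of the contraction $c'(\eta)$ is $2\ve^2$-close to $c'(\eta)$. It follows that $c_1$ has defect at most $8\ve^2\le\ve/4$ and is $(\ve+2\ve^2)$-close to $c$. We iterate, starting from $c=\mu$. The limit is a measurable cocycle $c:\Gamma\times G/P\to U(n)$ with $\|c(\gamma,b)-\mu(\gamma)\|\le\frac{17}{16}\cdot\frac43\,\delta\le2\delta$ almost everywhere.

The map $b(x)=s(x)^{-1}P$ from $X$ to $G/P$ pulls null sets back to null sets, and $b(px)=\kappa(p,x)b(x)$ for $p\in P$. Therefore
\[
\rho(p)=\big(p,\;x\mapsto c(\kappa(p,x),b(x))\big)
\]
is a homomorphism with $\rho(p)\sim_{2\delta}\ov\mu(p)$. It is continuous because $\kappa$ is continuous in measure.
\end{proof}

The next two lemmas depend on the invariant norm $\|\cdot\|_2$, and thus on the finiteness of $n$.

\begin{lemma}\label{conj}
Let $\rho,\rho'$ be lifts of $H$ with $\rho(h)\sim_\ve\rho'(h)$ for all $h$, where $\ve<1$. Then $\rho=u\rho'u^{-1}$ for some $u\in\cU$ with $\|u-1\|\le2\ve$.
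\end{lemma}

\begin{proof}
The group $H$ acts on $\cA$ by the $\|\cdot\|_2$-isometries $T\mapsto\rho(h)T\rho'(h)^{-1}$, meaning conjugation by $\rho'(h)$ followed by left multiplication by $\rho(h)\rho'(h)^{-1}\in\cU$. The closed convex hull of the orbit of $1$ in $L^2(X,M_n(\IC))$ is contained in $\{T\in\cA:\|T-1\|\le\ve\}$. Its element $T$ of least Hilbert norm is invertible and fixed by $H$. Then $T^*T$ commutes with $\rho'(H)$, so $u=T|T|^{-1}$ is fixed as well. Finally $\|u-T\|\le\ve$.
\end{proof}

We say that an element $a$ of a topological group {\it contracts} $y$ if $a^kya^{-k}\to1$ as $k\to+\infty$. The following is a form of Mautner's lemma.

\begin{lemma}\label{mautner}
Let $a\in\cG$.
\begin{itemize}
\item[{\rm (1)}] Above each element of $G$ there is at most one element contracted by $a$.
\item[{\rm (2)}] If $a$ contracts $y$, and $V\subset\cA$ is a finite dimensional subspace with $aVa^{-1}=V$, then $y$ commutes with every element of $V$.
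\end{itemize}
\end{lemma}

\begin{proof}
(1): The quotient $v\in\cU$ of two such elements is contracted by $a$, while $\|a^kva^{-k}-1\|_2=\|v-1\|_2$ for all $k$.

(2): Let $T\in V$, $y_k=a^kya^{-k}$ and $T_k=a^kTa^{-k}$. Then $\|yTy^{-1}-T\|_2=\|y_kT_ky_k^{-1}-T_k\|_2$. This tends to $0$, since $y_k\to1$ and $(T_k)$ is a bounded sequence in $V$.
\end{proof}

\begin{lemma}\label{finite}
If the image in $G$ of a subgroup of $\cG$ is not relatively compact, then the commutant of this subgroup in $\cA$ has dimension at most $n^2$.
\end{lemma}

\begin{proof}
By irreducibility and the Howe--Moore theorem, the image acts ergodically on $X$. For $S,T$ in the commutant, the function $x\mapsto\tr S(x)^*T(x)$ is invariant, hence essentially constant. So a finite orthonormal family in the commutant is orthonormal in $M_n(\IC)$ at almost every point.
\end{proof}

\section{Approximation by projective representations}

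In this section we prove Theorem \ref{proj}. We first recall the structure of $G$, see \cite{BT} and \cite{Ma}, Ch.~I. Let $A$ be the product of maximal split tori of the factors, where in $G_\infty$ we take the group $\exp\mathfrak a$ of an Iwasawa decomposition. Let $Z$ and $N$ be the centralizer and the normalizer of $A$, let $\Phi$ be the set of indivisible roots of all the factors, and let $U_\alpha$, $\alpha\in\Phi$, be the root groups. They are normalized by $Z$ and generate $G$.

\begin{itemize}
\item[(a)] For every positive system $\Psi\subset\Phi$, the groups $Z$ and $U_\alpha$, $\alpha\in\Psi$, generate a closed amenable subgroup $P_\Psi$, and $P_\Psi\cap N=Z$. Every $U_\alpha$ is contracted by some element of $A$.

\item[(b)] The reflection in $\alpha$ is induced by an element $n_\alpha\in N\cap U_\alpha U_{-\alpha}U_\alpha$. The group $M_\alpha=\langle Z,U_\alpha,U_{-\alpha}\rangle$ satisfies
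\[
M_\alpha=ZU_\alpha\{1,n_\alpha\}U_\alpha=ZU_\alpha\{1,n_\alpha\}U_{-\alpha}\,.
\]

\item[(c)] As the rank is at least two, $M_\alpha$ commutes with an element $a_\alpha\in A$ whose powers are unbounded.

\item[(d)] There is $l=l(G)$ such that every element of $G$ is a product of $l$ elements of root groups.
\end{itemize}

\n
To see (d), note that by Baire's theorem the word length with respect to the root groups is bounded on compact sets. By (b) it is at most $6$ on each of the subgroups $\{an_\alpha a^{-1}n_\alpha^{-1}:a\in A\}$ of $A$, and the product of these subgroups is cocompact in $Z$. Now use the Bruhat decomposition.

\medskip
Let $\mu$ be a $\delta$-representation with $\delta\le1/(150\,l)$. By Lemma \ref{exist}, every $P_\Psi$ has a $2\delta$-lift. The restrictions of these lifts to $Z$ are $4\delta$-close to each other. Conjugating them by means of Lemma \ref{conj}, we get $18\delta$-lifts $\rho_\Psi$ of the groups $P_\Psi$ which all agree on $Z$. If $\alpha\in\Psi$ and $a\in A$ contracts $U_\alpha$, then $\rho_\Psi(a)$ contracts $\rho_\Psi(U_\alpha)$. By Lemma \ref{mautner} (1), the restriction of $\rho_\Psi$ to $U_\alpha$ does not depend on $\Psi\ni\alpha$. We may therefore drop the index on $Z$ and on the root groups. For elements $u_i$ of root groups we have
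\begin{equation}\label{word}
\rho(u_1)\cdots\rho(u_l)\sim_{19l\delta}\ov\mu(u_1\cdots u_l)\,.
\end{equation}

Let $\cF\subset\cA$ be the commutant of all the groups $\rho(U_\alpha)$. By Lemma \ref{finite} it is a finite dimensional $*$-algebra. Let $\cT$ be the unitary group of its centre, and let $\cL<\cG$ be generated by $\cT$, $\rho(Z)$ and the $\rho(U_\alpha)$.

\begin{proposition}\label{kernel}
The torus $\cT$ is central in $\cL$, and $\cL\cap\cU=\cT$.
\end{proposition}

We first treat the subgroups $\cM_\alpha=\langle\cT,\rho(Z),\rho(U_\alpha),\rho(U_{-\alpha})\rangle$.

\begin{lemma}\label{levi}
The group $\cL$ commutes with $\cF$. Moreover $\cL\cap\cU\cap\cF=\cT$, and $\cM_\alpha\cap\cU=\cT$ for every $\alpha\in\Phi$.
\end{lemma}

\begin{proof}
For $z\in Z$, the element $\rho(z)$ normalizes every $\rho(U_\alpha)$, so it induces an automorphism $\theta$ of $\cF$. By (d) and (\ref{word}), $\rho(z)$ is $37l\delta$-close to an element commuting with $\cF$. Hence $\|\theta-{\rm id}\|\le74l\delta\le\frac12$. The same holds for all powers of $\theta$. The average $\Theta_k=\frac1k\sum_{j=0}^{k-1}\theta^j$ thus has an inverse of norm at most $2$. Since $(\theta-{\rm id})\Theta_k=\frac1k(\theta^k-{\rm id})\to0$, we get $\theta={\rm id}$. This proves the first assertion, and the second follows from it.

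By Lemma \ref{finite}, the commutant of $\rho(a_\alpha)$ in $\cA$ is finite dimensional. It is invariant under $\rho(A)$. Every $\rho(U_\beta)$, $\beta\in\Phi$, is contracted by an element of $\rho(A)$, so Lemma \ref{mautner} (2) shows that this commutant lies in $\cF$. Now $\cM_\alpha$ commutes with $\rho(a_\alpha)$, whence $\cM_\alpha\cap\cU\subset\cL\cap\cU\cap\cF=\cT$.
\end{proof}

\n
{\it Proof of Proposition {\rm\ref{kernel}}:} Centrality is contained in Lemma \ref{levi}. Fix a positive system $\Psi$ and put $\cP=\cT\rho_\Psi(P_\Psi)$, so that $\cP\cap\cU=\cT$. For each simple root $\alpha$ choose $m_\alpha\in\cM_\alpha$ above $n_\alpha$. Let $\cN$ be generated by $\cT$, $\rho(Z)$ and the $m_\alpha$.

Let $m\in\cN$ lie above $g\in N$. Then $m\rho(z)m^{-1}\in\rho(gzg^{-1})\cT$ for $z\in Z$, because by Lemma \ref{levi} this holds for the generators of $\cN$ and their inverses. We claim that
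\begin{equation}\label{weyl}
m\rho(u)m^{-1}=\rho(gug^{-1}),\quad\forall\beta\in\Phi,\ \forall u\in U_\beta\,.
\end{equation}
Indeed, let $a\in A$ contract $U_\beta$. The left hand side is contracted by $m\rho(a)m^{-1}$. Since $\cT$ is central in $\cL$, it is also contracted by $\rho(gag^{-1})$. So is the right hand side, and Lemma \ref{mautner} (1) applies.

Next we show that $\cL=\cP\cN\cP$. By (\ref{weyl}), $\cP$ and the $m_\alpha$ generate $\cL$. It is thus enough to prove that $m_\alpha^{\pm1}\cP m\subset\cP\cN\cP$ for $\alpha$ simple and $m\in\cN$. Let $\cP'$ be generated by the $\rho(U_\beta)$ with $\beta\in\Psi\setminus\{\alpha\}$. Then $\cP\subset\cP'\cM_\alpha$, and $m_\alpha$ normalizes $\cP'$ by (\ref{weyl}). Using (b) and $\cM_\alpha/\cT\cong M_\alpha$ we obtain
\[
m_\alpha^{\pm1}\cP m\subset\cP\cM_\alpha m\subset\cP\,\{1,m_\alpha\}\,\rho(U_\beta)\,m
\]
both for $\beta=\alpha$ and for $\beta=-\alpha$. For one of these two roots, (\ref{weyl}) gives $\rho(U_\beta)m\subset m\cP$, as required.

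Finally, suppose that $pmp'\in\cU$ with $p,p'\in\cP$ and $m\in\cN$. Then $m$ lies above some $z\in P_\Psi\cap N=Z$. By (\ref{weyl}), the element $\rho(z)^{-1}m$ of $\cN\cap\cU$ belongs to $\cF$, hence to $\cT$. So $pmp'\in\cP\cap\cU=\cT$. \hfill$\square$

\bigskip\n
{\it Proof of Theorem {\rm\ref{proj}}:} We take $C=300\,l$. If $\delta>1/(150\,l)$, the trivial representation will do. Otherwise we use the construction above. The product map $(\bigsqcup_\alpha U_\alpha)^l\to G$ is a continuous surjection of $\sigma$-compact metrizable spaces, so it has a Borel section. By (\ref{word}) this gives a Borel map $\sigma:G\to\cL$ with $\sigma(g)\sim_{19l\delta}\ov\mu(g)$. By Proposition \ref{kernel}, $\sigma(g)\sigma(h)\in\sigma(gh)\cT$.

Write $\sigma(g)=(g,r(g,\cdot))$ for almost all $g$, with $r:G\times X\to U(n)$ measurable, and put
\[
R(y,\gamma,x)=r\big(s(y)\gamma s(x)^{-1},x\big),\quad x,y\in X,\ \gamma\in\Gamma\,.
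\]
Let $p_1,\dots,p_k$ be the minimal central projections of $\cF$, and let $\cT(x)$ be the set of matrices $\sum t_jp_j(x)$ with $|t_j|=1$. For every $x$, the map $(y,\gamma)\mapsto s(y)\gamma s(x)^{-1}$ is a bijection $X\times\Gamma\to G$ which preserves the measure class. So, by Fubini's theorem, for almost all $(x,y,z)\in X^3$ and all $\gamma,\eta\in\Gamma$,
\begin{gather*}
\|R(y,\gamma,x)-\mu(\gamma)\|\le19l\delta,\qquad R(y,\gamma,x)\,p_j(x)=p_j(y)\,R(y,\gamma,x),\\
R(z,\gamma,y)R(y,\eta,x)\in R(z,\gamma\eta,x)\,\cT(x)\,.
\end{gather*}
Fix three points $x,y,z$ at which the $p_j$ are orthogonal projections with sum $Id$, and such that these relations hold for all six orderings of the points. Define
\[
\nu(\gamma)=R(y,e,x)^{-1}R(y,\gamma,x)\,.
\]
Then $\|\nu-\mu\|\le38l\delta$, and $\nu(\gamma)$ commutes with the $p_j(x)$. The matrices $R$ carry the tori $\cT(\cdot)$ to one another, so we may compute modulo these tori. From $R(y,\eta,x)\equiv R(y,e,z)R(z,\eta,x)$ we get $\nu(\eta)\equiv R(z,e,x)^{-1}R(z,\eta,x)$. Together with $R(y,\gamma,x)\equiv R(y,\gamma,z)R(z,e,x)$ this yields
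\[
\nu(\gamma)\nu(\eta)\equiv R(y,e,x)^{-1}R(y,\gamma,z)R(z,\eta,x)\equiv\nu(\gamma\eta)\,.
\]
Hence $\nu$ is a projective representation on the range of each $p_j(x)$. \hfill$\square$

\section{Ulam stability and central extensions}

Let $c_0:\Gamma\times\Gamma\to\Pi$ be a normalized cocycle defining $\wt\Gamma$. Let $\Omega$ be the set of characters $\chi$ of $\Pi$ such that $\Pi$ acts by $\chi$ in some non-zero finite dimensional unitary representation of $\wt\Gamma$. Equivalently, $\chi\circ c_0$ is the multiplier of a finite dimensional projective representation of $\Gamma$. Tensor products and duals show that $\Omega$ is a group.

\begin{lemma}\label{omega}
Property {\rm (D)} holds if and only if $\Omega$ is finite.
\end{lemma}

\begin{proof}
We may assume that $\Pi$ is infinite. Then $\Gamma$ is an $S$-arithmetic group in characteristic zero, up to a finite kernel (\cite{Ma}, Ch.~IX), so $\wt\Gamma$ is finitely generated. If (D) holds, a subgroup of finite index in $\Pi$ dies in all finite quotients of $\wt\Gamma$. It then dies in all finite dimensional representations, since finitely generated linear groups are residually finite. Conversely, every character of the image of $\Pi$ in a finite quotient of $\wt\Gamma$ belongs to $\Omega$, so this image has order at most $|\Omega|$.
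\end{proof}

\begin{theorem}\label{BM} {\rm (Burger--Monod \cite{BM}, Thm.~21)}

\medskip
For a higher rank lattice $\Gamma$, the comparison map $H^2_b(\Gamma,\IR)\to H^2(\Gamma,\IR)$ and the map $\Hom(\Pi,\IR)\to H^2(\Gamma,\IR)$, $\varphi\mapsto[\varphi\circ c_0]$, are injective and have the same image.
\end{theorem}

Here we have identified $H^2_c(G,\IR)$ with $\Hom(\Pi,\IR)$. In \cite{BM} the real factors are algebraically simply connected; this changes $\Gamma$ only by finite central kernels, which do not affect real cohomology, bounded or not. The canonical seminorm on $H^2_b(\Gamma,\IR)$ is a norm \cite{MM}. Through Theorem \ref{BM} it defines a norm on the finite dimensional space $\Hom(\Pi,\IR)$.

\bigskip\n
{\it Proof of Theorem {\rm\ref{crit}}:} (1): Since $\Omega$ is finite, there is $0<\ve_0\le\frac14$ such that $\|\varphi\|<\ve_0$ and $e^{2\pi i\varphi}\in\Omega$ imply $\varphi=0$. If $G$ has no Hermitian factor we take $\ve_0=\frac14$. As $D(\mu)\le2$ always, it suffices to consider $\delta$-representations $\mu$ with $C\delta<\ve_0$.

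Let $\nu=\bigoplus\nu_j$ be given by Theorem \ref{proj}, and let $q_j$ be the projections onto the summands. Write the multiplier of $\nu_j$ as $e^{2\pi ib_j}$ with $|b_j|\le\frac12$, and put $b=\sum b_jq_j$. Then
\[
\|b\|_\infty\le\tfrac14\df(\nu)\le\tfrac14(1+3C)\delta\le C\delta<\ve_0\,.
\]
The coboundary of $b_j$ takes integer values of modulus less than $1$, so $b_j$ is a bounded real cocycle. It is cohomologous to $\varphi_j\circ c_0$ for some $\varphi_j$ with $\|\varphi_j\|<\ve_0$. The existence of $\nu_j$ shows that $e^{2\pi i\varphi_j}\in\Omega$, so $\varphi_j=0$ and $b_j$ is trivial in $H^2_b(\Gamma,\IR)$. Thus
\[
b(\gamma,\eta)=\beta(\gamma)+\beta(\eta)-\beta(\gamma\eta)
\]
for a bounded function $\beta:\Gamma\to\sum\IR q_j$. From $2\beta(\gamma)=\beta(\gamma^2)+b(\gamma,\gamma)$ we get $\|\beta\|_\infty\le\|b\|_\infty$. Now $e^{-2\pi i\beta}\nu$ is a unitary representation at distance at most $(1+2\pi)C\delta$ from $\mu$.

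\medskip\n
(2): In this case $\Omega$ is an infinite subgroup of the compact Lie group $\Hom(\Pi,S^1)$. So there are arbitrarily small $\varphi\ne0$ with $e^{2\pi i\varphi}\in\Omega$. Represent $[\varphi\circ c_0]$ by a normalized bounded cocycle $b$ of small norm, in particular with $\|b\|_\infty<\frac14$. There is a projective representation $\nu:\Gamma\to U(n)$ with multiplier $e^{2\pi ib}$, and $\df(\nu)\le2\pi\|b\|_\infty$ is as small as we wish.

Suppose that $\|\nu-\rho\|<\sqrt2$ for a representation $\rho$, and put $u(\gamma)=\nu(\gamma)\rho(\gamma)^{-1}$. Then
\begin{equation}\label{twist}
u(\gamma)\cdot\rho(\gamma)u(\eta)\rho(\gamma)^{-1}=e^{2\pi ib(\gamma,\eta)}\cdot u(\gamma\eta)\,.
\end{equation}
For unitaries $v,w$ at distance less than $\sqrt2$ from $Id$, the principal logarithm satisfies $\tr\log vw=\tr\log v+\tr\log w$. Indeed, for $0\le t\le1$ the matrix $v^{-t}+w^t$ has positive definite real part, so $-1$ is not an eigenvalue of $v^tw^t$, and the identity follows by continuity in $t$. Applying this to both sides of (\ref{twist}), we see that $b$ is the coboundary of $\frac1{2\pi in}\tr\log u$. By Theorem \ref{BM} this contradicts $\varphi\ne0$. \hfill$\square$

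\begin{remark}\rm
The results of \cite{GLMR} cover all submultiplicative unitarily invariant matrix norms. Such a norm dominates the operator norm, is monotone on positive matrices, and does not increase under multiplication by contractions. Also, the polar part of a matrix is a nearest unitary to it. These are the properties used in our upper estimates. So for $\delta$ below the thresholds given in the proofs, Theorem \ref{proj} and Theorem \ref{crit} (1) hold for all these norms, with the same constants.
\end{remark}

\section{Stability for lattices in Hermitian groups}

It remains to prove Theorem \ref{deligne} and Corollary \ref{semi}. Let $G=G_\infty$. Property (D) says that the intersection of all finite index subgroups of $\wt\Gamma$ contains a finite index subgroup of the centre of $\wt G$. So it depends only on the commensurability class of $\wt\Gamma$ in $\wt G$. By Margulis' arithmeticity theorem (\cite{Ma}, Ch.~IX) we may assume that $\Gamma=\bG(\cO_F)$, where $\bG$ is a simply connected absolutely almost simple group over a number field $F$, and that $G=\prod_{v\in I}\bG(F_v)$. Here $I$ is the set of archimedean places at which $\bG$ is not compact. The remaining archimedean factors are compact and simply connected.

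\begin{theorem}\label{csp} {\rm (Deligne \cite{De})}

\medskip
If the congruence kernel of $\bG$ is central, then $\Gamma$ has property {\rm (D)}.
\end{theorem}

In this generality the result uses the finiteness of the metaplectic kernel \cite{PrR}; see also \cite{BLSW}, \S2.5 and \cite{St}, Thm.~3.2. As $G$ has rank at least two, the hypothesis holds if $\bG$ is $F$-isotropic \cite{Ra1}. It also holds if $\bG$ is of type $B_n$, $C_n$ $(n\ge2)$, $D_n$ $(n\ge5)$ or $E_7$ and has rank at least two at some real place (\cite{PlR}, Thm.~9.23 and 9.24). The other types with Hermitian real forms are $A_n$, $D_4$ and $E_6$. The first of them is the essential one.

\begin{proposition}\label{typeA}
Assume that $F$ is totally real, that $\bG(F_v)\cong SU(r_v,n-r_v)$ at every real place $v$, and that $G$ has rank at least two. Then $\Gamma$ has property {\rm (D)}.
\end{proposition}

We first recall the moduli space attached to $\bG$. We have $\bG=SU(B^{op},\dagger)$, where $B$ is a central simple algebra of degree $n$ over a totally imaginary quadratic extension $E$ of $F$, and $\dagger$ is an involution of the second kind. (If $n=2$, tensor the quaternion algebra defining $\bG$ with any such $E$.) Choose a positive involution $*$ of $B$ of the second kind, and $\beta=-\beta^*$ with $x^\dagger=\beta x^*\beta^{-1}$. The $B$-module $B$ with the form $\tr_{B/\IQ}(x\beta y^*)$ is a PEL datum whose group has derived group $\Res_{F/\IQ}\bG$.

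Let $E'\subset\IC$ be the Galois closure of $E$ and $\Sigma=\Hom(E,E')$. For a sufficiently small level and a suitable even integer $M$, there is a smooth quasi-projective scheme $\cS$ over $\cO_{E'}[1/M]$ classifying polarized abelian schemes with an action of an order $\cO_B$ and a level structure, of the type given by this datum (\cite{Ko2}, \S5; \cite{La}, \S1.4). We take $M$ so divisible that every $p\nmid M$ is unramified in $E'$, and $(\cO_B\otimes\IZ_p,*)$ is $M_n(\cO_E\otimes\IZ_p)$ with the conjugate transpose. Under $\cO_E$, the Lie algebra of the universal abelian scheme splits into bundles $\Lie_\tau$, $\tau\in\Sigma$, of rank $nr_\tau$. Here $\{r_\tau,r_{\bar\tau}\}=\{r_v,n-r_v\}$ if $\tau$ lies over $v$. Put $\lambda_\tau=\det\Lie_\tau$. We use two facts.

\begin{itemize}
\item[(S1)] (\cite{Ko2}, \S8) Every connected component of $\cS(\IC)$ is the quotient of the symmetric domain $\cD=G/K$ by a torsion-free group commensurable with $\Gamma$. If $\tau$ lies over $v\in I$, then $\lambda_\tau$ comes from the homogeneous line bundle on $\cD$ given by the character $\det^{\pm n}$ of the block $U(r_\tau)$ of $K_v=S(U(r_\tau)\times U(r_{\bar\tau}))$.

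\item[(S2)] (Viehmann--Wedhorn \cite{VW}, Thm.~6 (2) of the introduction) Let $k$ be an algebraic closure of the residue field of a prime $\fp\nmid M$ of $E'$, of characteristic $p$. Consider a principally quasi-polarized $p$-divisible group over $k$ with a compatible $\cO_B$-action, whose Lie algebra has $\tau$-component of dimension $nr_\tau$ for all $\tau$. Then it is the $p$-divisible group of a point of $\cS(k)$, the polarizations agreeing up to $\IZ_p^\times$.
\end{itemize}

\n
In (S2) we identify $\Sigma$ with $\Hom(\cO_E,k)$ by reduction modulo $\fp$. The Frobenius element $\sigma\in\Gal(E'/\IQ)$ of $\fp$ then acts by $\sigma\tau=\tau^p$, and it commutes with $\tau\mapsto\bar\tau$. Below, $[\tau|v]$ is $1$ if $\tau$ lies over $v$ and $0$ otherwise.

\begin{lemma}\label{curve}
Let $\fp\nmid M$ have Frobenius element $\sigma$. Let $\tau_0\in\Sigma$ lie over $v\in I$ and $\sigma\tau_0$ over $w\in I$. Assume that either $v\ne w$, or $\sigma=1$ and $2\le r_v\le n-2$. Then there is a morphism $f:\IP^1_k\to\cS_k$ with
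\[
\deg f^*\lambda_\tau=n\big([\tau|v]-p\,[\tau|w]\big),\quad\forall\tau\in\Sigma\,.
\]
\end{lemma}

\begin{proof}
Let $Y=\Sigma\times\{1,\dots,n\}$, with the involution $\ov{(\tau,j)}=(\bar\tau,j)$. If $v\ne w$, let $\sigma$ act on $Y$ through the first coordinate. Otherwise let $\sigma$ denote the permutation of $Y$ which acts by $(13)(24)$ on the second coordinate. Put $x_i=(\tau_0,i)$ and $y_i=\sigma x_i$ for $i=1,2$. The eight elements $x_i,y_i,\bar x_i,\bar y_i$ are distinct. By our assumptions there is $\epsilon:Y\to\{0,1\}$ with $\epsilon(\bar y)=1-\epsilon(y)$, $\sum_j\epsilon(\tau,j)=r_\tau$ and
\begin{equation}\label{eps}
\epsilon(x_1)=\epsilon(y_2)=0,\qquad\epsilon(x_2)=\epsilon(y_1)=1\,.
\end{equation}

Let $\ID$ be the covariant Dieudonn\'e module with $W(k)$-basis $(e_y)_{y\in Y}$ and
\[
{\sf F}e_y=p^{1-\epsilon(y)}e_{\sigma y},\qquad{\sf V}e_{\sigma y}=p^{\epsilon(y)}e_y\,.
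\]
Let $\cO_E$ act on $e_{(\tau,j)}$ through $\tau$. Choose $\theta=-\bar\theta\in\cO_E$ prime to $p$. Put $\langle e_y,e_{\bar y}\rangle=\tau(\theta)$ for $y=(\tau,j)$, all other products of basis vectors being zero. This form is perfect and alternating, and it satisfies $\langle{\sf F}\xi,{\sf F}\xi'\rangle=p\langle\xi,\xi'\rangle^{\rm Frob}$ and $\langle a\xi,\xi'\rangle=\langle\xi,\bar a\xi'\rangle$ for $a\in\cO_E$. So $\ID$ defines a principally quasi-polarized $p$-divisible group $X_0$ with $\cO_E$-action. The $\tau$-component of its Lie algebra $\ID/{\sf V}\ID$ has dimension $r_\tau$. By (S2), $X_0^n$ is the $p$-divisible group of a point $A_0\in\cS(k)$.

Let $\ID'\subset\ID$ be the lattice obtained by multiplying the basis vectors $e_{y_1},e_{\bar y_2}$ by $p$. Its dual $\ID''\supset\ID$ is obtained by dividing $e_{\bar y_1},e_{y_2}$ by $p$. From (\ref{eps}) and the distinctness of the eight elements one reads off
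\[
{\sf F}\ID''+{\sf V}\ID''\subset\ID'.
\]
Hence $\ID'$ defines an isogeny $X'\to X_0$, and the kernel $Q$ of the induced quasi-polarization of $X'$ is isomorphic to $\alpha_p^4$. The space $\Lie Q={\sf V}\ID''/{\sf V}\ID'$ has the basis $e_{x_1},e_{x_2},e_{\bar x_1},e_{\bar x_2}$. It is thus the sum of two planes, on which $\cO_E$ acts by $\tau_0$ and by $\bar\tau_0$. Subgroup schemes of $Q$ correspond to subspaces of $\Lie Q$, and the commutator pairing of $Q$ corresponds to a non-degenerate bilinear form on $\Lie Q$. Since $\bar a$ is adjoint to $a$, the two planes are isotropic and dual to each other.

Let $\IP^1$ parametrize the lines $\ell$ in the first plane, and let $\ell^\perp$ be the orthogonal line in the second. The spaces $\ell\oplus\ell^\perp$ form a bundle $\cE\cong\cO(-1)^2$. It is the Lie algebra of an $\cO_E$-stable maximal isotropic finite flat subgroup $H\subset Q\times\IP^1$. Let $A'\to A_0$ be the isogeny corresponding to $(X')^n\to X_0^n$, and put
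\[
A=(A'\times\IP^1)/H^n.
\]
This abelian scheme inherits the $\cO_B$-action and the level structure. Since $H^n$ is maximal isotropic in $Q^n$, the polarization of $A'$ descends to a polarization of $A$ of degree prime to $p$, as in \cite{MB}. The fibre over $\ell=ke_{x_1}$ is $A_0$, so the components of $\Lie A$ have the required ranks. We obtain a morphism $f:\IP^1_k\to\cS_k$.

The complex $[\Lie A'\otimes\cO\to\Lie A]$ represents the Lie complex of the group scheme $H^n$. But $H$ is also the kernel of the Frobenius morphism $\cE\to\cE^{(p)}$ of vector groups, which has differential zero. This gives an $\cO_E$-equivariant exact sequence
\[
0\longrightarrow\cE^n\longrightarrow\Lie A'\otimes\cO\longrightarrow\Lie A\longrightarrow(\cE^{(p)})^n\longrightarrow0\,.
\]
The ring $\cO_E$ acts by $\tau_0,\bar\tau_0$ on the two summands $\cO(-1)$ of $\cE$, and by $\sigma\tau_0,\sigma\bar\tau_0$ on the two summands $\cO(-p)$ of $\cE^{(p)}$. Taking degrees gives the formula.
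\end{proof}

\n
{\it Proof of Proposition {\rm\ref{typeA}}:} By Theorem \ref{csp} we may assume that $\bG$ is anisotropic, so that $\cS_\IC$ is projective. For $v\in I$ choose $\tau_v$ over $v$, and let $d_v:\Pi=\pi_1(K)\to\IZ$ be induced by the character of $K$ defining $\lambda_{\tau_v}$. We have $\Pi\cong\IZ^I$, and by (S1) the $d_v$ form a basis of $\Hom(\Pi,\IQ)$.

Let $\chi$ be a character of the image of $\Pi$ in a finite quotient of $\wt\Gamma$. We will show that $\chi^{nm}=1$, where $m$ is the number of roots of unity in $E'$. This implies (D). Write
\[
\chi=\exp\Big(\frac{2\pi i}N\sum_{v\in I}a_vd_v\Big),\qquad\lambda=\bigotimes_{v\in I}\lambda_{\tau_v}^{a_v},
\]
with integers $a_v$ and $N\ge1$.

On $\cD$, the bundle $\lambda$ is given by an automorphy factor $j:G\times\cD\to\IC^\times$, holomorphic in the second variable. On the simply connected space $\wt G\times\cD$ it has an $N$-th root $j^{1/N}$ which is again an automorphy factor, and which restricts to $\chi$ on $\Pi$. Let $\wt\Gamma'<\wt\Gamma$ be the preimage of the image of $\Pi$ in the given finite quotient. Then $\chi$ extends to a character $\chi'$ of $\wt\Gamma'$ with $(\chi')^N=1$. The quotient $j^{1/N}/\chi'$ is an automorphy factor for the finite index subgroup $\wt\Gamma'/\Pi$ of $\Gamma$, and its $N$-th power is $j$. By (S1) and GAGA, $\lambda$ is therefore the $N$-th power of a line bundle on some surjective finite \'etale cover of $\cS_\IC$.

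This cover, the line bundle and the isomorphism are defined over a finitely generated $\cO_{E'}[1/M]$-subalgebra of $\IC$. For all but finitely many primes $\fp$, this algebra has a homomorphism to $k$ extending reduction modulo $\fp$. For such $\fp$, the bundle $\lambda$ is an $N$-th power on a surjective finite \'etale cover of $\cS_k$. Since $\IP^1_k$ is simply connected, every $f:\IP^1_k\to\cS_k$ lifts to the cover, and so $N$ divides $\deg f^*\lambda$.

Now fix $w\in I$. If $|I|\ge2$, choose $v\in I\setminus\{w\}$ and $\sigma\in\Gal(E'/\IQ)$ with $\sigma\tau_v=\tau_w$. If $|I|=1$, take $v=w$ and $\sigma=1$; the rank assumption then says that $2\le r_v\le n-2$. In both cases Lemma \ref{curve} gives
\begin{equation}\label{cong}
n(a_v-p\,a_w)\equiv0\pmod N
\end{equation}
for almost all $\fp$ with Frobenius element $\sigma$.

Let $\zeta=e^{2\pi i/N}$, extend $\sigma$ to an automorphism $\wt\sigma$ of $E'(\zeta)$, and let $t\in\Gal(E'(\zeta)/E')\subset(\IZ/N)^\times$. By Chebotarev's theorem, each of $\wt\sigma$ and $\wt\sigma t$ is the Frobenius element of infinitely many primes of $E'(\zeta)$. So (\ref{cong}) holds for two primes $p,p'$, not dividing $N$, with $p'\equiv tp\pmod N$. Subtracting, we find $(t-1)na_w\equiv0\pmod N$. As $t$ is arbitrary, $\zeta^{na_w}$ lies in $E'$, and hence $\zeta^{nma_w}=1$. This holds for every $w\in I$, so $\chi^{nm}=1$. \hfill$\square$

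\bigskip
We reduce the two remaining types to type $A$ by finding suitable subgroups.

\begin{lemma}\label{sub}
Let $F$ be totally real and $\bG$ of type $D_4$ or $E_6$. Assume that $\bG$ has a compact maximal torus at every real place, and that $\bG(F_{v_0})$ is Hermitian, where $v_0\in I$. Then there are a finite extension $L/F$, an $L$-group $\bH$ satisfying the hypotheses of Proposition {\rm\ref{typeA}}, and an $F$-homomorphism $\Res_{L/F}\bH\to\bG$ such that $\pi_1(\bH(L\otimes_FF_{v_0}))$ has infinite image in $\pi_1(\bG(F_{v_0}))$.
\end{lemma}

\begin{proof}
The adjoint group of $\bG$ is the twist of a quasi-split adjoint group $\bG^*$ by a class $\xi\in H^1(F,\bG^*)$. Let $\Delta$ be the absolute root system and $W$ its Weyl group. Fix $\alpha\in\Delta$, and let $\Delta'$ consist of $\pm\alpha$ and all roots orthogonal to $\alpha$. This subsystem has full rank, and it is of type $4A_1$ in $D_4$ and $A_1+A_5$ in $E_6$. By hypothesis, the outer action $\Gal(\ov F/F)\to\Aut(\Delta)/W$ sends every complex conjugation to the class of $-1$. We lift it to a homomorphism $\vartheta$ into $\Aut(\Delta)$ which preserves $\Delta'$ and sends every complex conjugation to $-1$.

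For $E_6$ we have $\Aut(\Delta)=W\times\{\pm1\}$, and we take the lift with values in $\{\pm1\}$. For $D_4$ write $\Delta=\{\pm2e_i\}\cup\{\pm e_1\pm e_2\pm e_3\pm e_4\}$ and $\Delta'=\{\pm2e_i\}$. Here $-1\in W$, and the group $S_4$ of coordinate permutations maps onto $\Aut(\Delta)/W\cong S_3$. The outer action defines a totally real cubic \'etale $F$-algebra. By weak approximation at the real places and at two completely split primes, this algebra has a totally positive element with conjugates $x_1,x_2,x_3$ such that no $x_ix_j$, $i\ne j$, is a square in the splitting field. There are four triples $(t_1,t_2,t_3)$ with $t_i^2=x_1x_2x_3/x_i$ and $t_1t_2t_3=x_1x_2x_3$. They are totally real, and the Galois group permutes them transitively. Any two of them agree in exactly one coordinate, so the resulting homomorphism to $S_4$ lifts the outer action. We let $\vartheta$ be its product with the quadratic character of $F(\sqrt{-1})/F$.

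By the theorem of Gille \cite{Gi} and Raghunathan \cite{Ra2}, every lift of the outer action is the Galois action on the roots of some maximal $F$-torus of the quasi-split group. Let $T<\bG^*$ be such a torus for $\vartheta$. It is compact at all real places. Let $\bH^*\supset T$ be the semisimple $F$-subgroup with root system $\Delta'$. We will show that $\xi$ comes from a suitable class in $H^1(F,\bH^*)$.

Let $v$ be real. The compact form of $\bG^*$ is a twist by a class in $H^1(F_v,T)$. Taking it as base point, the map $H^1(F_v,T)\to H^1(F_v,\bG^*)$ becomes $T[2]\to T[2]/W$, and the compact roots of the twist by $t\in T[2]$ are the roots trivial on $t$ (\cite{Se}, III.4.5). So $\xi_v$ comes from $H^1(F_v,T)$, and we are free to move the set of compact roots by $W$. At $v_0$ we choose it as follows. For $D_4$ we make $\alpha$ one of two orthogonal non-compact roots, which exist since the real form is $\mathfrak{so}(2,6)$. Then at least two factors of $4A_1$ are non-compact. For $E_6$ the compact roots form a system $D_5$, and the positive non-compact roots are the $16$ weights of a half-spin representation. We make $\alpha$ compact. It is orthogonal to $8$ of these weights, so the factor $A_5$ has real form $SU(2,4)$. Let $\eta_v\in H^1(F_v,\bH^*)$ be the images of the classes so chosen.

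For a semisimple group ${\bf J}$ with maximal torus $T$, let $\pi({\bf J})$ be the quotient of the cocharacter group of $T$ by the coroot lattice. By \cite{Ko1}, \S\S1--2 and \cite{Bo}, \S5, at a finite place $v$ the set $H^1(F_v,{\bf J})$ is the group of coinvariants of $\pi({\bf J})$ under the local Galois group. Moreover there is an exact sequence
\[
H^1(F,{\bf J})\longrightarrow\bigoplus_vH^1(F_v,{\bf J})\longrightarrow\pi({\bf J})_{\Gal(\ov F/F)}\,,
\]
and both statements are functorial in ${\bf J}$. The map $\pi(\bH^*)\to\pi(\bG^*)$ is onto. So at the finite places, too, $\xi_v$ lifts to classes $\eta_v$, almost all trivial. The image of $(\eta_v)$ in the global coinvariants of $\pi(\bH^*)$ vanishes in those of $\pi(\bG^*)$. It is therefore represented by an element of the kernel of $\pi(\bH^*)\to\pi(\bG^*)$. Subtract this element from $\eta_v$ at one finite place. Then $(\eta_v)$ comes from a class $\eta\in H^1(F,\bH^*)$, and $\eta$ maps to $\xi$ by the Hasse principle for adjoint groups (\cite{PlR}, Thm.~6.22).

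Thus the twist of $\bH^*$ by $\eta$ is a subgroup of the adjoint group of $\bG$, and its simply connected cover maps to $\bG$. For $D_4$ this cover is $\Res_{L/F}\bH$, with $L/F$ totally real of degree four and $\bH$ of type $A_1$. For $E_6$ we take $L=F$ and let $\bH$ be the factor of type $A_5$. In both cases $\bH$ has compact maximal tori at all real places, and the places above $v_0$ already contribute rank at least two. Finally, let $\alpha'$ be a non-compact root of $\Res_{L/F}\bH$ at $v_0$. Its coroot is a loop in a maximal compact subgroup of $\bG(F_{v_0})$. The sum of the roots in the holomorphic tangent space is a character of this subgroup. It is non-trivial on the loop, since these roots include one of $\pm\alpha'$ and have pairwise non-negative inner products. So the loop has infinite order in $\pi_1(\bG(F_{v_0}))$.
\end{proof}

\n
{\it Proof of Theorem {\rm\ref{deligne}}:} Since $G$ has a compact Cartan subgroup, $F$ is totally real and $\bG$ has a compact maximal torus at every real place. We may assume that $G$ has a Hermitian factor. If $\bG$ is of type $A$, Proposition \ref{typeA} applies. If it is of type $B_n$, $C_n$ $(n\ge2)$, $D_n$ $(n\ge5)$ or $E_7$, the Hermitian factor has rank at least two and Theorem \ref{csp} applies.

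Let $\bG$ be of type $D_4$ or $E_6$. Let $v_0\in I$ be a Hermitian place and take $\bH$ as in Lemma \ref{sub}. A finite index subgroup $\Lambda$ of $\bH(\cO_L)$ is mapped into $\Gamma$. Passing to universal covers gives a homomorphism $\wt\Lambda\to\wt\Gamma$ which extends the map of fundamental groups. By Proposition \ref{typeA}, $\Lambda$ has property (D). Hence some element of infinite order of $\pi_1(\bG(F_{v_0}))$ dies in every finite quotient of $\wt\Gamma$. As $v_0$ runs through the Hermitian places, these elements generate a subgroup of finite index in $\Pi$. \hfill$\square$

\bigskip\n
{\it Proof of Corollary {\rm\ref{semi}} and Theorem {\rm\ref{main}}:} By Theorem \ref{crit} it is enough to check (D). In case (1) the group $\Pi$ is finite. Case (2) is Theorem \ref{deligne}. In case (3) the group $\bG$ is $F$-isotropic, and Theorem \ref{csp} applies. A simple Lie group falls under (1) if it is not Hermitian, and under (2) if it is. \hfill$\square$

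\begin{thebibliography}{GLMR}
\small

\bibitem[AEG]{AEG} S. Adams, G. Elliott, T. Giordano, Amenable actions of groups, Trans. Amer. Math. Soc. 344 (1994).

\bibitem[BG]{BG} E. Bachmat, E. Goren, On the non ordinary locus in Hilbert--Blumenthal surfaces, Math. Ann. 313 (1999).

\bibitem[BLSW]{BLSW} U. Bader, A. Lubotzky, R. Sauer, S. Weinberger, Stability and instability of lattices in semisimple groups, arXiv:2303.08943.

\bibitem[BT]{BT} A. Borel, J. Tits, Groupes r\'eductifs, Publ. Math. IH\'ES 27 (1965).

\bibitem[Bo]{Bo} M. Borovoi, Abelian Galois cohomology of reductive groups, Mem. Amer. Math. Soc. 132 (1998).

\bibitem[BM]{BM} M. Burger, N. Monod, Continuous bounded cohomology and applications to rigidity theory, Geom. Funct. Anal. 12 (2002).

\bibitem[BOT]{BOT} M. Burger, N. Ozawa, A. Thom, On Ulam stability, Israel J. Math. 193 (2013); arXiv:1010.0565.

\bibitem[DK]{DK} D. Damjanovi\'c, A. Katok, Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\IR^k$ actions, Discrete Contin. Dyn. Syst. 13 (2005).

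\bibitem[De]{De} P. Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, C. R. Acad. Sci. Paris 287 (1978).

\bibitem[Ga]{Ga} C. Gamm, $\ve$-representations of groups and Ulam stability, thesis, Leipzig, 2011.

\bibitem[Gi]{Gi} P. Gille, Type des tores maximaux des groupes semi-simples, J. Ramanujan Math. Soc. 19 (2004).

\bibitem[GLMR]{GLMR} L. Glebsky, A. Lubotzky, N. Monod, B. Rangarajan, Asymptotic cohomology and uniform stability for lattices in semisimple groups, arXiv:2301.00476.

\bibitem[Ka]{Ka} D. Kazhdan, On $\ve$-representations, Israel J. Math. 43 (1982).

\bibitem[Ko1]{Ko1} R. Kottwitz, Stable trace formula: elliptic singular terms, Math. Ann. 275 (1986).

\bibitem[Ko2]{Ko2} R. Kottwitz, Points on some Shimura varieties over finite fields, J. Amer. Math. Soc. 5 (1992).

\bibitem[La]{La} K.-W. Lan, Arithmetic compactifications of PEL-type Shimura varieties, Princeton Univ. Press, 2013.

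\bibitem[Ma]{Ma} G. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.

\bibitem[MM]{MM} S. Matsumoto, S. Morita, Bounded cohomology of certain groups of homeomorphisms, Proc. Amer. Math. Soc. 94 (1985).

\bibitem[MS]{MS} N. Monod, Y. Shalom, Cocycle superrigidity and bounded cohomology for negatively curved spaces, J. Differential Geom. 67 (2004).

\bibitem[MB]{MB} L. Moret-Bailly, Familles de courbes et de vari\'et\'es ab\'eliennes sur $\IP^1$, I and II, Ast\'erisque 86 (1981).

\bibitem[OAI]{OAI} OpenAI, Strong Ulam stability characterizes amenability, preprint, October 2026, github.com/openai/math.

\bibitem[PlR]{PlR} V. Platonov, A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.

\bibitem[PrR]{PrR} G. Prasad, A. Rapinchuk, Computation of the metaplectic kernel, Publ. Math. IH\'ES 84 (1996).

\bibitem[Ra1]{Ra1} M. S. Raghunathan, On the congruence subgroup problem, Publ. Math. IH\'ES 46 (1976); II, Invent. Math. 85 (1986).

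\bibitem[Ra2]{Ra2} M. S. Raghunathan, Tori in quasi-split groups, J. Ramanujan Math. Soc. 19 (2004).

\bibitem[Se]{Se} J.-P. Serre, Galois cohomology, Springer, 1997.

\bibitem[St]{St} M. Stover, Residual finiteness and discrete subgroups of Lie groups, arXiv:2407.07680.

\bibitem[Ul]{Ul} S. Ulam, A collection of mathematical problems, Interscience, 1960.

\bibitem[VW]{VW} E. Viehmann, T. Wedhorn, Ekedahl--Oort and Newton strata for Shimura varieties of PEL type, Math. Ann. 356 (2013); numbering as in arXiv:1011.3230.

\bibitem[Zi]{Zi} R. Zimmer, Ergodic theory and semisimple groups, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
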